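\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}{{\em Example}}

\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\O{\mathcal{O}}
\def\A{\mathcal{A}}
\def\p{\mathfrak{p}}
\def\P{\mathfrak{P}}
\def\m{\mathfrak{m}}
\def\s{\mathfrak{s}}
\def\Tr{\mathrm{Tr}}

\title{Unit-Distance Graphs over Real Quadratic Fields with the Chromatic Number of the Plane and Any Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Woodall showed that the rational plane can be colored with two colors so that points at unit distance differ in color. Over real quadratic fields three or four colors often suffice, while the real plane needs six or seven. To our knowledge, no quadratic field was known to need five. We prove that there is a modulus $N_0$ such that, for every positive $d\equiv-1\pmod{N_0}$, the plane over $\Q(\sqrt d)$ has the same chromatic number as the real plane. This value is attained by finite point sets whose unit-distance graphs have arbitrarily large girth. The proof is built from the unit-magnitude quotients $\pi/\bar\pi$ used in the construction of perfect space-time codes.
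\end{abstract}

\section{Introduction}

\subsection{Definition of the Problem}

The \emph{unit-distance graph} of a set $X\subseteq\R^2$ has vertex set $X$ and joins every pair of points at distance one. We write $\chi(X)$ for its chromatic number. It is known that $\chi(\R^2)\le7$. The lower bound was raised to five in \cite{deGrey} and recently to six in \cite{OpenAI}. By \cite{dBE}, the value $\chi(\R^2)$ is attained by a finite set. Two long-standing questions ask how simple such a set can be.

\begin{itemize}
\item \emph{Small field of coordinates}. How large can $\chi(F^2)$ be when $F$ is a real quadratic field? We have $\chi(\Q^2)=2$ by \cite{Woodall}. The fields $\Q(\sqrt d)$ were studied in \cite{Johnson,Fischer,Moorhouse,Madore}, where reduction modulo small primes gives upper bounds of $2$, $3$ or $4$ for many residue classes of $d$. The general problem is recorded in \cite{Soifer}. The $5$-chromatic graphs in \cite{deGrey,Parts} use fields of larger degree.

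\item \emph{Large girth}. How large can $\chi(X)$ be when the graph has no short cycles? Answering Erd\H{o}s, O'Donnell \cite{ODonnell} constructed $4$-chromatic unit-distance graphs of any girth. The question for five colors is raised in \cite{Soifer}, already for triangle-free graphs.
\end{itemize}

\subsection{New Results}

We show that neither restriction lowers the chromatic number, even when both are imposed together.

\begin{thm}\label{thm:main}
There is a positive integer $N_0$ such that, for every positive integer $d\equiv-1\pmod{N_0}$,
\[
\chi\bigl(\Q(\sqrt d)^2\bigr)=\chi(\R^2).
\]
For every such $d$ and every $g$, there is a finite set $X\subset\Q(\sqrt d)^2$ whose unit-distance graph has girth greater than $g$ and chromatic number $\chi(\R^2)$.
\end{thm}

\subsubsection{Additional properties of the construction}

\begin{itemize}
\item \emph{Six colors}. Combined with \cite{OpenAI}, the theorem gives chromatic number at least six. This is the only place where a result of \cite{OpenAI} is used.
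\item \emph{Least possible degree}. Degree two cannot be lowered, because $\chi(\Q^2)=2$.
\item \emph{Induced graphs}. All pairs of $X$ at distance one are edges. The girth is not obtained by ignoring some of them.
\item \emph{Explicit moduli}. Any finite graph with chromatic number $k$ yields an explicit modulus that forces $k$ colors. Table~\ref{tab:moduli} gives one for $k=5$.
\end{itemize}

The theorem does not decide whether $\chi(\R^2)$ is six or seven, and the sets $X$ come from an existence argument.

\subsubsection{Summary of the method}

Elia, Sethuraman and Kumar \cite{ESK} constructed perfect space-time codes from the element $\pi/\bar\pi$, where $\pi$ lies over a split prime selected by congruences. This element has magnitude one, yet its valuations at $\pi$ and $\bar\pi$ are $1$ and $-1$. In \cite{ESK} the first property balances the transmitted energy and the second makes the element a non-norm.

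Here the first property makes the element an edge of the graph. The second makes it expand at a split prime, and we use this expansion to show that a coloring can gain nothing from such primes. Congruences on $d$ then make all small primes split. The remaining primes are large and contribute little, so a coloring of $\Q(\sqrt d)^2$ faces essentially the same constraints as a coloring of $\R^2$.

\section{Forcing a Monochromatic Edge}

\subsection{The General Structure}

Let $F\subset\R$ be a totally real number field of degree $r$. We identify $F^2$ with $K=F(i)$. Let $n=2r$, let $\O$ be the ring of integers of $K$, and let a bar denote conjugation over $F$. We embed $K$ in $K_\infty=K\otimes\R=\C^r$. There $|x|$ is the largest modulus of a coordinate, and the trace is $\Tr(x)=2\,\mathrm{Re}\sum_jx_j$. The unit vectors form the group
\[
T=\{u\in K:\ u\bar u=1\}.
\]
It is dense in $T_\infty=\{t\in\C^r:|t_j|=1\text{ for all }j\}$, because every such $t$ has the form $z/\bar z$ and $K$ is dense in $K_\infty$.

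A prime $\p$ of $F$ is \emph{split} if $\p\O=\P\bar\P$ with $\P\ne\bar\P$, or equivalently if the completion $F_\p$ contains $i$. Throughout this section we fix $Q\ge2$ and assume the following.

\begin{itemize}
\item[(H)] Every prime of $F$ that divides $2$, or has norm less than $Q$, is split.
\end{itemize}

We put $\lambda=2\sqrt Q/(Q-1)$.

Every $u\in T$ satisfies $v_{\bar\P}(u)=-v_\P(u)$, so it is a unit at all non-split primes. Hence $T$ lies in the ring $A$ of elements of $K$ that are integral at all non-split primes. This ring contains $\O[1/5]$ and is therefore dense in $K_\infty$. It is the increasing union of the fractional ideals
\[
\mathfrak a_Y=\prod_{\p\ \mathrm{split},\ N\p\le Y}(\p\O)^{-Y},\qquad Y=1,2,\dots
\]

A \emph{character} is an additive homomorphism to $\R/\Z$, and values of characters are compared modulo one. We write $e(y)=\exp(2\pi iy)$ and $\xi_u(x)=\xi(ux)$. Let $\widehat A$ be the compact group of characters of $A$. Let $\A\subset\widehat A$ consist of the \emph{archimedean} characters $x\mapsto\Tr(\tau x)$, $\tau\in K_\infty$.

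\subsubsection{Requirement on the non-archimedean characters}

The main work of the paper is the following estimate.

\begin{prop}\label{prop:rigid}
Let $\nu$ be a finite positive Borel measure on $\widehat A$ that is invariant under $\xi\mapsto\xi_u$ for all $u\in T$. If $\nu(\A)=0$, then
\[
\Bigl|\int e(\xi(1))\,d\nu(\xi)\Bigr|\le\lambda\,\nu(\widehat A).
\]
\end{prop}
\begin{IEEEproof}
See Section~\ref{ss:combine}.
\end{IEEEproof}

We first show what it implies for colorings.

\begin{prop}\label{prop:color}
Let $G$ be a finite unit-distance graph in $\R^2$ with $E$ edges and chromatic number greater than $k$. Let $c:A\to\{1,\dots,k\}$ be a random coloring whose law is invariant under the maps $x\mapsto b+ux$, $b\in A$, $u\in T$. Then
\[
\Pr\bigl(c(0)=c(1)\bigr)\ge\frac1E-\lambda.
\]
\end{prop}
\begin{IEEEproof}
Let $U_x$, $x\in A$, be the translation operators on $L^2$ of the law of $c$. Let $f_j$ be the indicator of the event $c(0)=j$. Its spectral measure $\nu_j$ on $\widehat A$ is determined by
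\[
\int e(\xi(x))\,d\nu_j=\langle U_xf_j,f_j\rangle=\Pr\bigl(c(0)=c(x)=j\bigr).
\]
The right side is unchanged when $x$ is replaced by $ux$, so $\nu_j$ is $T$-invariant. So are its restrictions to $\A$ and to the complement of $\A$.

Let $\mathcal H$ be the closed subspace of those $f$ for which $U_xf\to f$ as $x\in A$ tends to $0$ in $K_\infty$. A function lies in $\mathcal H$ exactly when its spectral measure is carried by $\A$. One direction is dominated convergence. For the other, $\langle U_xf,f\rangle$ extends to a continuous positive definite function on $K_\infty$, and Bochner's theorem applies. Thus the orthogonal projection $g_j$ of $f_j$ on $\mathcal H$ has spectral measure $\nu_j|_{\A}$.

The space $\mathcal H$ contains the constants and is closed under complex conjugation and absolute values. Hence $\sum_jg_j=1$ and each $g_j$ is real. Also $g_j\ge0$, since $\max(g_j,0)$ lies in $\mathcal H$ and is at least as close to $f_j$. By continuity, the action of $A$ on $\mathcal H$ extends to a unitary action of $K_\infty$ that preserves constants and positivity. The function
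\[
\Psi(x)=\sum_j\langle U_xg_j,g_j\rangle,\qquad x\in K_\infty,
\]
is continuous and $T$-invariant. It therefore equals $\Psi(1)$ on all of $T_\infty$.

Place $G\subset\C$ in $K_\infty$ by $x\mapsto(x,\dots,x)$. Adjacent vertices then differ by an element of $T_\infty$. At almost every sample point, $(U_xg_j)_j$ is a probability vector for each vertex $x$. Color the vertices independently with these probabilities. Some edge is always monochromatic, so
\[
\sum_{xy\in E(G)}\ \sum_j(U_xg_j)(U_yg_j)\ge1.
\]
Integration gives $\Psi(1)\ge1/E$. Finally,
\[
\Pr\bigl(c(0)=c(1)\bigr)=\Psi(1)+\sum_j\int_{\widehat A\setminus\A}e(\xi(1))\,d\nu_j.
\]
The measures $\nu_j$ have total mass one together. By Proposition~\ref{prop:rigid}, the last sum has modulus at most $\lambda$.
\end{IEEEproof}

We now prepare the three families of unit vectors that prove Proposition~\ref{prop:rigid}. Below, $C$ and the implied constants may depend on $K$, $Q$ and the fixed parameters $\delta$, $Y$. They never depend on the large parameters $Z$ and $P$.

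\subsection{Unit-Magnitude Elements with a Small Denominator}

For a positive integer $m$ let
\[
T_m=\{\beta/\bar\beta:\ \beta\in(\O/m\O)^\times\}.
\]
For $\kappa\in(\Z/Z\Z)^r$, let $e(\kappa/Z)\in T_\infty$ be defined coordinatewise. The first family is evenly spread modulo every $m\le Z$, although its common denominator has only $(\log Z)^C$ digits.

\begin{lem}\label{lem:gen}
For every large integer $Z$ there are nonzero $\beta_1,\dots,\beta_J\in\O$ and $\kappa_1,\dots,\kappa_J\in(\Z/Z\Z)^r$ with the following properties. Put $\gamma_j=\beta_j/\bar\beta_j$ and $D=\prod_jN_{K/\Q}(\beta_j)$, and let $b_1,\dots,b_J$ be independent uniform bits.
\begin{enumerate}
\item $\log D\le(\log Z)^C$.
\item $|\gamma_j-e(\kappa_j/Z)|\le1/(JZ)$ for all $j$.
\item For $1\le m\le Z$, let $\mathcal J_m$ be the set of $j$ with $\beta_j$ prime to $m$. Then
\[
\Bigl(\prod_{j\in\mathcal J_m}\gamma_j^{b_j}\bmod m,\ \sum_{j\in\mathcal J_m}b_j\kappa_j\Bigr)
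\]
is within total variation distance $1/Z$ of the uniform law on $T_m\times(\Z/Z\Z)^r$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
See Appendix~\ref{app:gen}.
\end{IEEEproof}

We call $\gamma=\prod_{j=1}^J\gamma_j^{b_j}$ the \emph{random product of level $Z$}. Both $D\gamma$ and $D\gamma^{-1}$ lie in $\O$. Even spreading is useful because of the next bound.

\begin{lem}\label{lem:local}
Let $\m$ be an ideal of $\O$ containing the positive integer $m$. Suppose that all prime factors of $\m$ lie over odd primes of $F$ of norm at least $Q$. If $\psi$ is a nonzero character of $\O/\m$, then
\[
\bigl|\E_{u\in T_m}e(\psi(u))\bigr|\le\lambda.
\]
\end{lem}
\begin{IEEEproof}
See Appendix~\ref{app:local}.
\end{IEEEproof}

\subsection{Detecting Structure with Gaussian Primes}

The second family uses quotients of Gaussian primes $\pi_1,\dots,\pi_t$. For $I\subseteq\{1,\dots,t\}$ write $\pi_I=\prod_{j\in I}\pi_j$. Given $M$, we call a character $\xi$ of $K$ \emph{structured} if there are
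\begin{itemize}
\item an integer $m$ with $1\le m\le M$,
\item a point $\tau\in K_\infty$ with $|\tau|\le M$, and
\item a set $I$ with $|I|\ge2t/3$,
\end{itemize}
such that
\begin{equation}\label{eq:structured}
\xi(x)=\Tr(\tau x)\quad\text{for all }x\in m\pi_I^{-1}\O.
\end{equation}

\begin{lem}\label{lem:core}
Fix $0<\delta<1$. For every large integer $P$ there are an integer $M\ge P$ with $\log M\le(\log P)^C$, Gaussian primes $\pi_1,\dots,\pi_t$ with $t\ge\sqrt P$, and a finitely supported random $w\in T$, such that:
\begin{enumerate}
\item each value of $w$ has a positive integer $H_w\le M$ with $H_ww^{\pm1}\in\O$;
\item every character $\xi$ of $K$ with $|\E\,e(\xi(w))|\ge\delta$ is structured.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
See Appendix~\ref{app:core}.
\end{IEEEproof}

The point is that $t$ is much larger than any fixed power of $\log M$. The lattice in (\ref{eq:structured}) is therefore extremely fine compared with $1/M$.

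\subsection{Combining the Families}\label{ss:combine}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:rigid}]
Fix $0<\delta<1$ and a positive integer $Y$. In terms of the Bessel function $J_0$,
\[
\int_{T_\infty}e(\Tr(\tau t))\,dt=\prod_jJ_0(4\pi|\tau_j|).
\]
Choose $R$, depending only on $\delta$, such that this has modulus at most $\delta$ when $|\tau|>R$. Let $\A(R,Y)$ be the closed set of those $\xi\in\widehat A$ that agree on $\mathfrak a_Y$ with $\Tr(\tau\,\cdot)$ for some $|\tau|\le R$.

We will construct finitely supported random $h,\gamma\in T$ such that every $\xi\in\widehat A$ satisfies
\begin{equation}\label{eq:pointwise}
\bigl|\E\,e(\xi(h\gamma))\bigr|\le\lambda+4\delta+\Pr\bigl(\xi_h\in\A(R,Y)\bigr).
\end{equation}
Integrating this and using the invariance of $\nu$ gives
\[
\Bigl|\int e(\xi(1))\,d\nu\Bigr|\le(\lambda+4\delta)\,\nu(\widehat A)+\nu(\A(R,Y)).
\]
The sets $\A(R,Y)$ decrease with $Y$. Their intersection lies in $\A$, because the ball $|\tau|\le R$ is compact. Letting $Y\to\infty$ and then $\delta\to0$ proves the proposition. It remains to establish (\ref{eq:pointwise}).

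\emph{Step 1: The random unit vector.} Take $P$ large, and take $M$, $\pi_j$ and $w$ from Lemma~\ref{lem:core}. Let $\gamma$ be the random product of level $Z=M^2$, with its integer $D$.

Let $\mathcal S$ consist of the split primes of $F$ that divide $2D$ or have norm at most $\max(Y,Q)$. Put
\[
\s=\prod_{\p\in\mathcal S}\p\O,\qquad s=\lceil n\log_2(MD)\rceil+Y.
\]
All valuations of $\gamma$, of $w$, and of positive integers up to $M$ have absolute value at most $s$. Moreover $\gamma$ is a unit at primes not dividing $\s$. Hence $\gamma\in\s^{-s}$, and also $\mathfrak a_Y\subseteq\s^{-s}$.

Choose one prime $\P$ over each $\p\in\mathcal S$. Let $f$ be $4s$ times the class number of $K$, and let $\alpha$ generate $(\prod\P)^f$. The third family consists of the powers of
\[
\Gamma=\alpha/\bar\alpha\in T.
\]
This element has valuation $f$ at each chosen $\P$, valuation $-f$ at each $\bar\P$, and valuation zero elsewhere.

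Let $L=\lceil1/\delta\rceil$, let $a$ be uniform on $\{1,\dots,L\}$, and put $h=\Gamma^aw$. The variables $a,w,\gamma$ are independent. The integer $H=N_{K/\Q}(\alpha)^LD$ satisfies
\[
H(\Gamma^a\gamma)^{\pm1}\in\O,\qquad\log H\le(\log P)^C.
\]

\emph{Step 2: A single archimedean part.} Fix $\xi$ and extend it to a character of $K$, which is possible because $\R/\Z$ is divisible. Suppose that $y$ is a value of $\Gamma^a\gamma$ for which $\xi_y$ is structured, with data $m,\tau,I$. Then
\[
\xi=\Tr(\tau y^{-1}\,\cdot)\quad\text{on}\quad ym\pi_I^{-1}\O\supseteq Hm\pi_I^{-1}\O.
\]
Let $y'$ be a second such value, with data $m',\tau',I'$. Comparing the two descriptions shows that
\[
(\tau y^{-1}-\tau'y'^{-1})\,Hmm'/\pi_{I\cap I'}
\]
lies in the lattice dual to $\O$ under the trace form. Since $|I\cap I'|\ge t/3$, this point has size at most $2M^3H2^{-t/3}$. That bound tends to zero as $P\to\infty$, so for large $P$ the point is zero.

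Thus $\tau_*=\tau y^{-1}$ is the same for all such $y$, and $|\tau_*|\le M$. The character $\zeta=\xi-\Tr(\tau_*\,\cdot)$ vanishes on $ym\O$ for each of them.

\emph{Step 3: Exponents near or beyond the ends.} Call an exponent $a$ \emph{active} if $\xi_{\Gamma^a\gamma}$ is structured for some value of $\gamma$. If $a$ is not active, averaging over $w$ first gives
\[
\bigl|\E_{w,\gamma}\,e(\xi(\Gamma^aw\gamma))\bigr|\le\delta.
\]
If no exponent is active, this proves (\ref{eq:pointwise}). Otherwise let $a_-$ and $a_+$ be the least and greatest active exponents, with witnesses $y_\pm$ and integers $m_\pm$. These two exponents have total probability at most $2\delta$.

\emph{Step 4: Exponents between the ends.} Fix $a$ with $a_-<a<a_+$, and fix $w$. The character $\zeta_h$ vanishes on the fractional ideal
\[
h^{-1}y_-m_-\O+h^{-1}y_+m_+\O.
\]
At a chosen prime $\P$, the first summand has valuation at most $-f+3s\le-s$. At $\bar\P$ the second summand has valuation at most $-s$. At every other prime, the first summand has valuation at most that of the integer $m=m_-H_w\le Z$.

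Consequently $\zeta_h$ vanishes on $\m\s^{-s}$, where $\m$ is the part of $m\O$ prime to $\s$. Since $\s^{-s}/\m\s^{-s}\cong\O/\m$, there is a character $\psi$ of $\O/\m$ with
\[
\zeta_h(x)=\psi(x\bmod\m)\quad\text{for }x\in\s^{-s}.
\]
By (H) and the definition of $\mathcal S$, the ideal $\m$ satisfies the hypothesis of Lemma~\ref{lem:local}.

Now condition on the bits $b_j$ with $j\notin\mathcal J_m$, and let $\gamma'$ be the corresponding factor of $\gamma$. It is a unit modulo $\m$. By Lemma~\ref{lem:gen}, the conditional expectation of
\[
e(\xi(h\gamma))=e\bigl(\Tr(\tau_*h\gamma)+\psi(\gamma)\bigr)
\]
equals
\[
\int_{T_\infty}e(\Tr(\tau_*t))\,dt\cdot\E_{u\in T_m}e(\psi(\gamma'u))+O(M/Z).
\]
Here we replaced the average over $e(\kappa/Z)$ by an integral and used the rotation invariance of that integral. The error is at most $\delta$ for large $P$. There are three cases.
\begin{itemize}
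\item If $\psi\ne0$, Lemma~\ref{lem:local} bounds the modulus by $\lambda+\delta$.
\item If $\psi=0$ and $|\tau_*|>R$, the modulus is at most $2\delta$.
\item If $\psi=0$ and $|\tau_*|\le R$, then $\xi_h\in\A(R,Y)$.
\end{itemize}
Together with Step~3, this proves (\ref{eq:pointwise}).
\end{IEEEproof}

\section{Finite Graphs of Any Girth}

We prove a statement for all totally real fields and then specialize it.

\begin{thm}\label{thm:general}
Let $G$ be a finite unit-distance graph in $\R^2$ with $E\ge1$ edges. Let $F\subset\R$ be a totally real number field. Suppose that every prime of $F$ that divides $2$, or has norm at most $4E^2+1$, splits in $F(i)$. Then for every $g$ there is a finite subset of $F^2$ whose unit-distance graph has girth greater than $g$ and chromatic number at least $\chi(G)$.
\end{thm}

Hypothesis (H) holds with $Q=4E^2+2$. Since $(Q-1)^2/Q>4E^2$, we have
\[
\rho:=\frac1E-\lambda>0.
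\]
Put $k=\chi(G)-1$.

\subsection{Sets with Many Monochromatic Edges}

\begin{lem}\label{lem:robust}
There are finite sets $B\subset A$ and integers $\Delta$, with $\Delta$ and $|B|/\Delta$ both arbitrarily large, such that the unit-distance graph of $B$ has maximum degree at most $\Delta$ and every $k$-coloring of $B$ has at least $\rho|B|\Delta/4$ monochromatic edges.
\end{lem}
\begin{IEEEproof}
For a finite nonempty set $\mathcal S$ of split primes and an integer $s\ge1$, let $\s=\prod_{\p\in\mathcal S}\p\O$ and $\Theta=T\cap\s^{-s}$.

Consider the elements of $T$ that are units away from $\s$. Their valuations, at one prime over each member of $\mathcal S$, define a homomorphism to $\Z^{\mathcal S}$. The kernel is finite by Kronecker's theorem. The image has finite index, as the quotients $\alpha/\bar\alpha$ with $\alpha$ generating a power of a prime show. The set $\Theta$ is the preimage of the cube $[-s,s]^{\mathcal S}$, so it is finite. Put $\Delta=|\Theta|$. Every subset of $\s^{-s}$ has maximum degree at most $\Delta$.

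Enumerate $A$ and $T$. For each $l$ we make the following choices in order.
\begin{itemize}
\item Choose $\mathcal S$ so that the first $l$ elements of $A$ and of $T$ are integral away from $\s$.
\item Choose $s$ so large that $\Delta\ge l$, and that for each of these elements $x$, all but a fraction $1/l$ of the $u\in\Theta$ satisfy $ux\in\s^{-s}$.
\item Choose a box $B$ in the lattice $\s^{-s}$ with $|B|\ge l\Delta$. Take it so large that translation by any element of $\Theta$, or by any of these products $ux\in\s^{-s}$, moves at most a fraction $1/l$ of $B$ outside $B$.
\end{itemize}

Suppose that for infinitely many $l$ some coloring $c_l$ of $B$ has fewer than $\rho|B|\Delta/4$ monochromatic edges. Extend $c_l$ arbitrarily to $A$. Consider the random coloring $x\mapsto c_l(b+ux)$, with $(b,u)$ uniform on $B\times\Theta$.

Translating its argument by $x_0\in A$ replaces $(b,u)$ by $(b+ux_0,u)$. Rotating its argument by $u_0\in T$ replaces $(b,u)$ by $(b,uu_0)$. Each operation changes the law of $(b,u)$ by $o(1)$ in total variation. A subsequential weak limit is therefore an invariant random coloring. It satisfies $\Pr(c(0)=c(1))\le\rho/2$, contradicting Proposition~\ref{prop:color}.
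\end{IEEEproof}

\subsection{Removing Short Cycles}

We sample vertices and then delete a few, as in \cite{Erdos}. The sample is analyzed with the algorithm of \cite{KW}, in the manner of \cite{NS}.

\begin{IEEEproof}[Proof of Theorem~\ref{thm:general}]
Take $B$ and $\Delta$ from Lemma~\ref{lem:robust}. Put $N=|B|$ and $\eta=\rho/8$, and order the vertices.

Given an independent set $I$, start with $S=\emptyset$ and $V=B$. While some vertex of $V$ has more than $\eta\Delta$ neighbors in $V$, take the first such vertex $v$. If $v\in I$, add it to $S$ and remove it and its neighbors from $V$. Otherwise remove only $v$ from $V$. On termination:
\begin{itemize}
\item $S\subseteq I\subseteq S\cup V$ and $|S|\le N/(\eta\Delta)$;
\item $V$ induces a graph of maximum degree at most $\eta\Delta$;
\item $V$ is determined by $S$, since running the algorithm on $S$ repeats the same steps.
\end{itemize}

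Let $S_1,\dots,S_k$ be disjoint outputs, with associated sets $V_1,\dots,V_k$, and let $W=B\setminus\bigcup V_j$. Color each vertex outside $W$ by the first $V_j$ containing it, and color $W$ arbitrarily. At most $\eta N\Delta/2+|W|\Delta$ edges are monochromatic. Lemma~\ref{lem:robust} thus gives $|W|\ge\eta N$. For large $\Delta$, the set $W'=W\setminus\bigcup S_j$ has at least $\eta N/2$ elements.

Let $X_0$ contain each vertex independently with probability $p=C_0/\Delta$, where $C_0\ge1/\eta$ is a constant. Put $\theta=k/(\eta C_0)$. A tuple $(S_j)$ has total size $z\le\theta pN$, and there are at most $(kN)^z/z!$ tuples of size $z$. By Chernoff's bound, the probability that $\bigcup S_j\subseteq X_0$ and $|W'\cap X_0|\le\eta pN/4$ is at most $p^z\exp(-\eta pN/16)$. Moreover,
\[
\sum_{z\le\theta pN}\frac{(kpN)^z}{z!}\le\exp\bigl(\theta pN(1+\log(k/\theta))\bigr).
\]
Fix $C_0$ so large that $\theta(1+\log(k/\theta))\le\eta/32$. Since $pN\to\infty$, with probability tending to one the stated event occurs for no tuple.

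If a subset of $X_0$ is $k$-colorable, its color classes produce a tuple inside $X_0$, and the subset misses the corresponding $W'$. Hence, with probability tending to one, $X_0$ cannot be made $k$-colorable by deleting at most $\eta pN/4$ vertices.

Two distinct unit circles meet in at most two points. So $B$ has at most $2N\Delta^{l-2}$ cycles of length $l$. The expected number of cycles of length at most $g$ in $X_0$ is therefore at most
\[
2gC_0^{g-1}\,pN/\Delta=o(pN).
\]
By Markov's inequality, with probability tending to one there are at most $\eta pN/4$ such cycles. Deleting one vertex from each leaves the required set.
\end{IEEEproof}

\subsection{Choice of the Quadratic Field}

\begin{IEEEproof}[Proof of Theorem~\ref{thm:main}]
By \cite{dBE}, choose a finite unit-distance graph $G$ with $\chi(G)=\chi(\R^2)$. Let it have $E$ edges, and put
\begin{equation}\label{eq:modulus}
N_0=8\prod_{\substack{p\le4E^2+1\\ p\equiv3\ (\mathrm{mod}\ 4)}}p,
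\end{equation}
the product being over primes. If $d>0$ and $d\equiv-1\pmod{N_0}$, then $d\equiv3\pmod4$, so $F=\Q(\sqrt d)$ is a real quadratic field.

For each prime $p$ dividing $N_0$, the number $-d$ is a square in $\Q_p$. Hence every completion of $F$ over $p$ contains $i$. For $p\equiv1\pmod4$, the field $\Q_p$ already contains $i$. Theorem~\ref{thm:general} now gives finite subsets of $F^2$ of any girth with chromatic number at least $\chi(\R^2)$. The opposite inequality holds for every subset of the plane.
\end{IEEEproof}

\section{Recent Developments and Related Methods}

The closest earlier work is \cite{OpenAI}. It passes from an arbitrary coloring of the algebraic plane to an invariant random coloring and then to a continuous factor, using a rigidity theorem for laws of discontinuous characters. Proposition~\ref{prop:color} follows that outline. The approach was extended to other distances and dimensions in \cite{Davies,KKV} and to independence ratios in \cite{LiSu}.

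In the algebraic plane, rotations from fields of all degrees are available. Over one number field the exact rigidity statement fails, because an inert prime supports invariant measures whose Fourier coefficients are Kloosterman sums. Proposition~\ref{prop:rigid} is the replacement, and it is proved here without the theorem of \cite{OpenAI}.

Lemma~\ref{lem:core} is related to the averaging arguments of \cite{Host,BLMV} for $\times2,\times3$ problems. The action of $\pi/\bar\pi$ on characters was used for the pyjama problem in \cite{Manners,KL,Li}. Such quotients also underlie the counterexample to the unit-distance conjecture described in \cite{Remarks}, where the degree of the field tends to infinity. Lemma~\ref{lem:gen} uses random generators in the spirit of \cite{AR}.

\section{Examples}

The proof of Theorem~\ref{thm:main} applies to any $G$. If $d\equiv-1$ modulo the number in (\ref{eq:modulus}), then $\chi(\Q(\sqrt d)^2)\ge\chi(G)$, with witnesses of any girth. Table~\ref{tab:moduli} lists two cases. By Dirichlet's theorem, $d$ may be taken prime.

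\begin{table}[h]
\caption{Bounds on the Primes in the Modulus (\ref{eq:modulus})}
\label{tab:moduli}
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Graph $G$ & $\chi(G)$ & $E$ & $4E^2+1$\\
\hline
Moser spindle & 4 & 11 & 485\\
\hline
Parts \cite{Parts} & 5 & 2442 & 23\,853\,457\\
\hline
\end{tabular}
\end{table}

\begin{ex}
Some condition on small odd primes is necessary. Let $F=\Q(\sqrt7)$. The prime over $2$ splits in $F(i)$, but a prime over $3$ has residue field $\mathbb F_3$ and is inert. Reduction at this prime maps $A$ to $\mathbb F_3[i]$ and $T$ into $\{\pm1,\pm i\}$. Coloring $x+iy$ by $x+y\bmod3$ is then proper on $A$. Treating each coset of $A$ in the same way gives the known bound $\chi(F^2)\le3$.
\end{ex}

\section{Conclusion}

The chromatic number of the plane is attained over $\Q(\sqrt d)$ for all positive $d$ in one residue class, and it is attained there by induced unit-distance graphs of any girth. In particular, the Hadwiger--Nelson problem is equivalent to finding the largest chromatic number of a real quadratic plane. The moduli we obtain are large, and we do not know the least $d$ that requires five colors.

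\appendices

\section{Proof of Lemma~\ref{lem:gen}}\label{app:gen}

Put $J=\lceil(\log Z)^{n+2}\rceil$ and fix a $\Z$-basis of $\O$. Independently for each $j$, do the following.
\begin{itemize}
\item Pick $\kappa_j$ uniformly in $\{0,\dots,Z-1\}^r$.
\item Pick $y_j\in\O$ uniformly among the elements with coordinates in $\{0,\dots,Z^3-1\}$.
\item Let $z_j\in\O$ be a nearest point to $Z^5e(\kappa_j/(2Z))$, chosen as a function of $\kappa_j$, and put $\beta_j=y_j+z_j$.
\end{itemize}
Then $\beta_j=Z^5e(\kappa_j/(2Z))+O(Z^3)$. Hence $\beta_j\ne0$ and $\gamma_j=e(\kappa_j/Z)+O(Z^{-2})$. Properties 1) and 2) hold for every outcome once $Z$ is large.

Fix $m\le Z$. The joint law of all the pairs $(\beta_j\bmod m,\kappa_j)$ has density at most $(1+Z^{-2})^{nJ}\le2$ with respect to the uniform law. Under the uniform law, $\beta_j$ is a unit modulo $m$ with probability
\[
\phi\ge\prod_{p\mid m}(1-1/p)^n\ge(1+\log_2Z)^{-n}.
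\]
Given that it is a unit, $(\gamma_j,\kappa_j)$ is uniform on the group $\mathcal G=T_m\times(\Z/Z\Z)^r$.

Let $\theta:\mathcal G\to\C^\times$ be a nontrivial homomorphism. The Fourier coefficient at $\theta$ of the law in 3) is
\[
c(\theta)=\prod_{j\in\mathcal J_m}\frac{1+\theta(\gamma_j,\kappa_j)}2.
\]
Under the uniform law, $\E|c(\theta)|^2=(1-\phi/2)^J$. The total variation distance in 3) is at most $(\sum_{\theta\ne1}|c(\theta)|^2)^{1/2}$, and $|\mathcal G|\le Z^{n+r}$. By Markov's inequality, 3) fails for this $m$ with probability at most
\[
2Z^{n+r+2}\exp(-\phi J/2).
\]
Since $\phi J\ge2^{-n}(\log Z)^2$ for large $Z$, the sum over $m\le Z$ is less than one. \hfill$\Box$

\section{Proof of Lemma~\ref{lem:local}}\label{app:local}

By the Chinese remainder theorem, the average is a product of averages indexed by the primes of $F$ dividing $m$. Each has modulus at most one. Choose $\p$ for which the component $\psi_\p$ is nonzero. Then $\p$ is odd and has norm $q\ge Q$. It suffices to bound this factor by $2\sqrt q/(q-1)$, which decreases with $q$.

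Let $l\ge1$ be least such that $\psi_\p$ vanishes on $\p^l\O$. Put $\mathcal R=\O_F/\p^l$, where $\O_F$ is the ring of integers of $F$. Since $\p$ is odd, $\O/\p^l\O=\mathcal R[i]$.

The map $\beta\mapsto\beta/\bar\beta$ takes $\mathcal R[i]^\times$ onto the whole circle $u\bar u=1$. Indeed, both $\beta=1+u$ and $\beta=i(1-u)$ satisfy $\beta=u\bar\beta$. Their norms add up to $4$, so one of them is a unit. Thus we are averaging over the circle in $\mathcal R[i]$. By the same fact, the reduction of a uniform point is uniform on the circle over $\mathbb F_q$, which has $q\pm1$ points.

Fix a nontrivial homomorphism $\omega$ from the additive group of $\mathbb F_q$ to $\C^\times$. Identify $\p^{l-1}\mathcal R$ with $\mathbb F_q$. On $\p^{l-1}\mathcal R[i]$ we can write
\[
e(\psi_\p(x+iy))=\omega(b_1x+b_2y),\qquad(b_1,b_2)\ne(0,0).
\]

Suppose first that $l=1$. Detecting the equation $x^2+y^2=1$ with $\omega$ and evaluating two Gauss sums gives
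\[
\sum_{x^2+y^2=1}\omega(b_1x+b_2y)=\pm\sum_{z\ne0}\omega\Bigl(-z-\frac{b_1^2+b_2^2}{4z}\Bigr).
\]
Weil's bound \cite{Weil} states that $|\sum_{z\ne0}\omega(az+b/z)|\le2\sqrt q$ whenever $(a,b)\ne(0,0)$. This proves the claim.

Suppose now that $l\ge2$. For $y\in\p^{l-1}\mathcal R$, the element $1+iy$ lies on the circle. Replace $u=u_1+iu_2$ by $u(1+iy)$ and average over $y$. The result is zero unless $b_2u_1-b_1u_2=0$ in $\mathbb F_q$. This line meets the circle in at most two points, so the factor has modulus at most $2/(q-1)$. \hfill$\Box$

\section{Proof of Lemma~\ref{lem:core}}\label{app:core}

\paragraph{Construction of $w$}
Fix an integer $\ell\ge1$ with $\exp(-\ell/4)\le\delta^2/8$. Let $v$ be the random product of level $Z=P^\ell$, with its integer $D$.

Put $t=\ell\lceil\sqrt P\rceil$. Choose distinct primes $p_1,\dots,p_t\le P$ that are congruent to $1$ modulo $4$ and divide neither $D$ nor the discriminant of $K$. This is possible for large $P$. The number of primes up to $P$ in this class has order $P/\log P$, and only $(\log P)^C$ of them are excluded. Write $p_j=\pi_j\bar\pi_j$ in $\Z[i]$.

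Divide the indices into $\ell$ groups of equal size. Let the random set $S$ contain one uniformly chosen index from each group, independently. Put $\gamma_S=\bar\pi_S/\pi_S$.

Let $\Lambda=D^{-1}\O$ and $\eta=\delta^2/(16\pi n)$. The characters of $\Lambda$ form the quotient of $K_\infty$ by the dual lattice of $\Lambda$. Partition this torus into $N_1=O(D^n)$ \emph{cells}, so that two characters in one cell differ by $\Tr(\tau_0\,\cdot)$ with $|\tau_0|\le\eta$.

Let $b$ be least with $2^b\ge8N_1/\delta^2$. For each of the first $b$ primes congruent to $1$ modulo $4$, choose a Gaussian factor $\pi$. Let $\mathcal U$ be the set of all subproducts of the quotients $\pi/\bar\pi$. By unique factorization, $|\mathcal U|=2^b$. The product $D_0$ of these $b$ primes is a common denominator of $\mathcal U$, and $\log D_0\le(\log P)^C$.

With $u$ uniform on $\mathcal U$, and $u,S,v$ independent, define
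\[
w=u\gamma_Sv,\qquad M=4D_0^2P^\ell D.
\]
Property 1) holds with $H_w=D_0D\prod_{j\in S}p_j$.

\paragraph{Two rotations in one cell}
Suppose that $|\E\,e(\xi(w))|\ge\delta$. Classify the $u\in\mathcal U$ by the cell of $\xi_u|_\Lambda$. Choose $u$ uniformly, and then choose $u'$ uniformly in the class of $u$. Applying Cauchy--Schwarz over $S$, $v$ and the class gives
\[
\delta^2\le\E_{u,u'}\,\E_{S,v}\,e\bigl((\xi_u-\xi_{u'})(\gamma_Sv)\bigr).
\]
We have $\Pr(u=u')\le N_1/2^b\le\delta^2/8$. So for some $u\ne u'$ in one class, the inner average has modulus at least $7\delta^2/8$. Write
\[
\xi_u-\xi_{u'}=\Tr(\tau_0\,\cdot)+\zeta,
\]
where $|\tau_0|\le\eta$ and $\zeta$ vanishes on $\Lambda$. Since $|\gamma_Sv|=1$, removing the first term changes the average by at most $2\pi n\eta=\delta^2/8$. Hence
\begin{equation}\label{eq:large}
\bigl|\E_{S,v}\,e(\zeta(\gamma_Sv))\bigr|\ge3\delta^2/4.
\end{equation}

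\paragraph{Most primes carry no obstruction}
Let $I$ be the set of $j$ for which $\zeta$ vanishes on $\pi_j^{-1}\Lambda$. For fixed $S$, the map $y\mapsto\zeta(\gamma_Sy/D)$ is a character of
\[
\O/\pi_S\O=\prod_{j\in S}\O/\pi_j\O.
\]
Since $\bar\pi_S$ is prime to $\pi_S$, its $j$th component is zero exactly when $j\in I$.

The integer $m_S=\prod_{j\in S}p_j$ is at most $Z$ and is prime to $D$. The group $T_{m_S}$ maps onto $(\O/\pi_S\O)^\times$, because we may prescribe $\beta$ modulo $\pi_S$ and take $\beta\equiv1$ modulo $\bar\pi_S$. By Lemma~\ref{lem:gen}, the residue of $Dv$ is therefore within total variation distance $1/Z$ of a uniform unit modulo $\pi_S$.

Each ring $\O/\pi_j\O$ is a product of fields with at least five elements. For a nonzero character $\psi$ of such a ring, the average of $e(\psi)$ over the units has modulus at most $1/4$. Let $f_1,\dots,f_\ell$ be the fractions of indices outside $I$ in the $\ell$ groups. The left side of (\ref{eq:large}) is then at most
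\[
\frac2Z+\prod_{l=1}^{\ell}\Bigl(1-\frac34f_l\Bigr)\le\frac2Z+\exp\Bigl(-\frac34\sum_lf_l\Bigr).
\]
If $|I|<2t/3$, then $\sum_lf_l>\ell/3$, and the bound is at most $2/Z+\delta^2/8$. This contradicts (\ref{eq:large}) for large $P$. Thus $|I|\ge2t/3$.

\paragraph{Conclusion of the proof}
The $\pi_j$ are pairwise coprime, so $\zeta$ vanishes on $\sum_{j\in I}\pi_j^{-1}\Lambda=\pi_I^{-1}\Lambda$. In particular,
\[
\xi((u-u')x)=\Tr(\tau_0x)\quad\text{for }x\in\pi_I^{-1}\O.
\]
The number $\mu=D_0(u-u')$ is a nonzero Gaussian integer of modulus at most $2D_0$. Put $m=\mu\bar\mu$ and $\tau=\tau_0/(u-u')$. Then $1\le m\le M$, $|\tau|\le\eta D_0\le M$, and $m\in(u-u')\O$. This gives (\ref{eq:structured}). \hfill$\Box$

\end{document}
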